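\documentclass{amsart}

\usepackage[mathscr]{eucal}
\usepackage{amssymb,amsthm,amsmath,enumerate,hyperref}

\numberwithin{equation}{section}
\swapnumbers
\newtheorem{Thm}[equation]{Theorem}
\newtheorem*{Thm*}{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Not}[equation]{Notation}
\newtheorem{Exa}[equation]{Example}
\newtheorem{Conv}[equation]{Convention}
\newtheorem{Rem}[equation]{Remark}

\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Perf}{Perf}
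\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}
\newcommand{\Loc}{\operatorname{Loc}_{\otimes}}
\newcommand{\cK}{\mathscr{K}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\cG}{\mathscr{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\unit}{\mathbf{1}}
\newcommand{\ideal}[1]{\langle #1\rangle}
\newcommand{\potimes}[1]{^{\otimes #1}}

\begin{document}

\title[Smooth tt-categories are stratified]{A Hilbert Basis Theorem in tensor-triangular geometry and the stratification of smooth categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over a field of positive characteristic, we prove that a smooth tensor-triangulated category satisfying the splitting principle has noetherian spectrum and is stratified. Nothing is assumed about its cohomology rings. The theorem applies to smooth varieties, to finite group schemes and to every smooth $E_\infty$-algebra. Its proof rests on a Nullstellensatz: after a change of base field, every point of the spectrum becomes rational. In the smooth case, rational points carry finite-dimensional objects which take over the role of residue fields.
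\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Much of tensor-triangular geometry (tt-geometry) grew out of two classification theorems, one in commutative algebra and one in modular representation theory. We recall them side by side.

\begin{Thm*}[Hilbert; Neeman~\cite{Neeman}]
Let $R$ be a smooth commutative algebra over a field. The space $\Spec(R)$ is noetherian, and its subsets classify the localizing subcategories of the derived category of~$R$.
\end{Thm*}

\begin{Thm*}[Friedlander--Suslin~\cite{FS}; Benson--Iyengar--Krause--Pevtsova~\cite{BIK,BIKP}]
Let $G$ be a finite group scheme over a field~$k$. The space $\Proj(\mathrm{H}^*(G,k))$ is noetherian, and its subsets classify the localizing $\otimes$-ideals of the stable module category of~$G$.
\end{Thm*}

Balmer~\cite{Balmer16} showed that a similar pair, Going-Up and Quillen Stratification, comes from a single theorem about separable extensions. He also singled out the obstacle to carrying more commutative algebra over to tt-geometry, namely the lack of residue fields. That obstacle is visible in the pair above. The first theorem is proved with residue fields. The second goes through finite generation of cohomology and detection on elementary subgroups, both of which are particular to the example.

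We show that noetherianity and stratification have a common cause in the two situations: \emph{the diagonal is compact}. This condition makes sense in any enhanced tt-category, and it produces a substitute for residue fields.

\section{Statement of results}

Throughout, $k$ is a field of characteristic $p>0$. A \emph{tt-category} over~$k$ is a small, idempotent-complete, $k$-linear, stable symmetric monoidal $\infty$-category in which every object is dualizable. We write $\Spc(\cK)$ for its spectrum~\cite{Balmer05} and $\Ind(\cK)$ for the associated big category. \emph{Algebra} means $E_\infty$-algebra unless we say otherwise.

\begin{Def}
The \emph{diagonal} $\Delta\in\Ind(\cK\otimes_k\cK)$ is the image of the unit under the right adjoint of the multiplication $\cK\otimes_k\cK\to\cK$. We call $\cK$ \emph{smooth} if $\Delta$ is compact.
\end{Def}

Since $\cK$ is self-dual, this is the usual smoothness of the underlying dg category. For $\cK=\Perf(A)$ it says that $A$ is a perfect $A\otimes_kA$-module.

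\begin{Def}
We say that $\cK$ satisfies the \emph{splitting principle} if every point of $\Spc(\cK)$ is in the image of $\Spc(F)$ for some tt-functor $F:\cK\to\Perf(A)$, with $A$ an algebra depending on the point.
\end{Def}

This holds trivially if the unit generates~$\cK$. It also holds if $\cK$ is generated by finitely many vector bundles on an algebraic stack, by the classical splitting principle (Example~\ref{exa:split}).

For a field $\ell$ of characteristic~$p$, let $\kappa_\ell=\ell\otimes_{\Fp}\Fp^{tS^1}$. This is an algebra with $\pi_*\kappa_\ell=\ell[u^{\pm1}]$ and $|u|=2$, so all its modules are free.

\begin{Def}
Let $\cK$ be smooth and $\ell/k$ a field extension. A \emph{skyscraper} is a non-zero object $M$ of $\cK\otimes_k\kappa_\ell$ such that the external product $M\boxtimes M$, formed over~$\kappa_\ell$, lies in the thick $\otimes$-ideal generated by the diagonal.
\end{Def}

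A skyscraper is supported at one point, so it lies over one point of $\Spc(\cK)$. Moreover $\Hom^*(X,M)$ has finite rank over $\ell[u^{\pm1}]$ for every $X\in\cK$ (Lemma~\ref{lem:sky}). Here is our main result.

\begin{Thm}
\label{thm:main}
Let $\cK$ be a smooth tt-category over~$k$ which satisfies the splitting principle.
\begin{enumerate}[\rm(a)]
\item The space $\Spc(\cK)$ is noetherian.
\item The category $\Ind(\cK)$ is stratified: the Balmer--Favi support is a bijection from its localizing $\otimes$-ideals to the subsets of $\Spc(\cK)$.
\item Every point $z\in\Spc(\cK)$ has a skyscraper $M$ over it. For any such~$M$ and any $T\in\Ind(\cK)$, we have $z\in\Supp(T)$ if and only if $T\otimes M\neq0$.
\item There are finitely many affine varieties $S_i$ over $\bar k$ and objects $\cM_i$ of $\cK\otimes_k\kappa_{\bar k}\otimes_{\bar k}\Perf(S_i)$ whose non-zero fibers are skyscrapers, such that every point of $\Spc(\cK)$ lies under one of these fibers.
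\end{enumerate}
\end{Thm}

Part~(c) is an abstract form of Dade's Lemma. Part~(d) is what remains of Quillen Stratification in this generality: finitely many varieties account for the whole spectrum. For categories generated by the unit, smoothness is the only hypothesis.

\begin{Cor}
\label{cor:rings}
Let $A$ be any smooth $E_\infty$-algebra over~$k$. Then $\Spc(\Perf(A))$ is noetherian and its subsets classify the localizing subcategories of $A$-modules.
\end{Cor}

The ring $\pi_*A$ need not be noetherian here, nor bounded in either direction. The stratification theorems we know of, such as \cite{Neeman,BIK,BIKP,BCHV}, start from a noetherian ring of operators, or else descend stratification from categories where it is already known~\cite{BHS,BHSZ}. In Theorem~\ref{thm:main}, noetherianity is a conclusion.

The main ingredient does not need smoothness. Let $\cL$ be a tt-category over~$\kappa_\ell$. We call $x\in\Spc(\cL)$ \emph{rational} if $\Spc(\cL\otimes_{\kappa_\ell}\cL)$ has exactly one point over~$(x,x)$. For a variety over an algebraically closed field, this condition singles out the closed points.

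\begin{Thm}[Nullstellensatz]
\label{thm:null}
Let $\cK$ be a tt-category over~$k$ which satisfies the splitting principle. Every point of $\Spc(\cK)$ is the image of a rational point of $\cK\otimes_k\kappa_\ell$, for some field extension~$\ell/k$.
\end{Thm}

In characteristic zero, one finds points by mapping a ring spectrum to a periodic field~\cite{Mathew,BSY}. In odd characteristic such maps need not exist~\cite{Riedel}. We therefore never construct a functor to a field. Instead, we show that a point which is not rational carries a non-constant \emph{function}, in the form of a self-map of a compact object.

Several tools are borrowed. We use Jeff Smith's idempotents and the argument for centrality of self-maps from Hopkins--Smith~\cite{HS}. Passing to a field extension to make a point closed goes back to~\cite{BIKP} in this subject, and reduction to the diagonal goes back to Serre. Proposition~\ref{prop:amalg} is a form of the ``nerves of steel'' property. This property fails in general~\cite{BHR}, and its relation to Schur-finiteness is the subject of~\cite{Hyslop,Schur}. We claim no novelty for that proposition and include a short proof.

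Our results have limits. We do not know whether the splitting principle can be dropped from Theorem~\ref{thm:main}. We do not treat characteristic zero. We also do not identify $\Spc(\cK)$ with the spectrum of a cohomology ring, which for finite group schemes is the separate theorem of~\cite{FP}.

Sections~\ref{se:rank} and~\ref{se:eigen} are preparatory. We prove Theorem~\ref{thm:null} in Section~\ref{se:null} and, after a study of families in Section~\ref{se:line}, Theorem~\ref{thm:main} in Section~\ref{se:diag}. Examples come last.

\section{Germs, rank and amalgamation}
\label{se:rank}

\begin{Conv}
We write $\Spc(A)$ for $\Spc(\Perf(A))$, and we speak of points of~$\cK$ or of~$A$. An object \emph{vanishes} at~$z$ if it belongs to the prime~$z$. We write $\ideal{X}$ for the thick $\otimes$-ideal generated by~$X$, and $\Loc(T)$ for the localizing $\otimes$-ideal generated by~$T$.

We use the following facts from~\cite{Balmer05,BHS} freely. We have $Y\in\ideal{X}$ if and only if $\supp(Y)\subseteq\supp(X)$. The constructible sets are the finite unions of sets $\supp(X)\smallsetminus\supp(Y)$. They generate the compact Hausdorff \emph{patch topology}, for which tt-functors induce continuous maps. The functor $\Spc$ turns filtered colimits into limits.

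We write $\cK(U)$ for the idempotent-complete localization to a quasi-compact open~$U$, and $\cK_z$ for the one at a point~$z$. The latter is \emph{local}: products of non-zero objects are non-zero. For $\cK=\Perf(A)$, we have $\cK_z=\Perf(A_z)$ for an algebra~$A_z$.
\end{Conv}

\begin{Def}
The morphisms $f$ of~$\cK_z$ such that $f\otimes N=0$ for some non-zero $N\in\cK_z$ form a $\otimes$-ideal of morphisms in the homotopy category. The category of \emph{germs} $\cG_z$ is the idempotent completion of the quotient. We say that a morphism is zero, nilpotent or invertible \emph{at~$z$} if it is so in~$\cG_z$.
\end{Def}

An object of $\cK$ is zero in $\cG_z$ exactly when it vanishes at~$z$. A morphism is invertible at~$z$ exactly when its cone vanishes at~$z$. An idempotent of $X$ in $\cG_z$ becomes a true idempotent on some $X\otimes N$. Hence products of non-zero objects of $\cG_z$ are non-zero, and a tt-functor with $w\mapsto z$ induces a functor $\cG_z\to\cG_w$ that kills no non-zero object.

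\begin{Lem}
\label{lem:compact}
Let $\{N_i\}$ be a family of objects closed under~$\otimes$. If a self-map $v$ of~$X$ is nilpotent at every point of $\bigcap_i\supp(N_i)$, then some $v\otimes N_i$ is nilpotent.
\end{Lem}

\begin{proof}
If $v$ is nilpotent at~$z$, there are $N\notin z$ and $Y\in z$ such that $v\otimes N$ is nilpotent in $\cK/\ideal{Y}$. The telescope $X[v^{-1}]$ is then killed by the Balmer--Favi idempotent of the constructible neighborhood $\supp(N)\smallsetminus\supp(Y)$ of~$z$. By patch-compactness, finitely many such sets cover some $\supp(N_i)$. So $X[v^{-1}]\otimes N_i=0$.
\end{proof}

We mostly apply this to a tt-functor $F:\cK\to\cL$ with $\cK$ local. The fiber over the closed point is $\bigcap_{N\neq0}\supp(FN)$. Taking $v=1$, we see that $\supp(X)$ meets this fiber if $X\otimes FN\neq0$ for all $N\neq0$.

\begin{Def}
The \emph{rank} $\rk_z(X)$ of $X\in\cG_z$ is the supremum of the $n\geq0$ such that $eX\potimes{n}\neq0$ for every non-zero idempotent $e\in\Fp S_n$.
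\end{Def}

If this condition holds for~$n$, it holds for all smaller integers. Rank is preserved by tt-functors and by suspension. For $X\in\cK$ we have
\begin{equation}
\label{eq:locus}
\{\,z\mid\rk_z(X)\geq n\,\}=\supp\Big(\bigotimes_{e\neq0}eX\potimes{n}\Big).
\end{equation}

\begin{Lem}
\label{lem:rank}
\begin{enumerate}[\rm(a)]
\item Let $X,Y\in\cG_z$ with $Y\neq0$ and $n=\rk_z(X)+1<\infty$. Then $e\cdot\ind_{S_{n-1}}^{S_n}(X\potimes{(n-1)}\otimes Y)\neq0$ for all non-zero idempotents $e\in\Fp S_n$. In particular $\rk_z(X\oplus Y)>\rk_z(X)$.
\item For $f:X\to Y$ in $\cK_z$, we have $\rk_z(\cone f)\leq\rk_z(Y\oplus\Sigma X)$. Equality holds if $f\otimes T=0$ for some $T\in\Ind(\cK_z)$ such that $T\otimes N\neq0$ for all non-zero $N\in\cK_z$. In particular it holds if $f$ is zero at~$z$.
\item If $X\in\Perf(A)$, some non-zero idempotent $e$ satisfies $eX\potimes{n}=0$. So all ranks are finite in a category satisfying the splitting principle.
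\end{enumerate}
\end{Lem}

\begin{proof}
(a) The right $\Fp S_{n-1}$-module $e\Fp S_n$ is projective and non-zero. So the object in question has a summand $e'X\potimes{(n-1)}\otimes Y$ with $e'\neq0$.

(b) Put $Z=\cone f$. Then $Z\potimes{n}$ has a finite $S_n$-equivariant filtration with associated graded $(Y\oplus\Sigma X)\potimes{n}$, which gives the inequality. If $f\otimes T=0$, the filtration of $Z\otimes T$ splits. Treating one factor at a time, so does that of $Z\potimes{n}\otimes T$. The filtration of the retract $eZ\potimes{n}\otimes T$ therefore consists of monomorphisms. Hence $eZ\potimes{n}=0$ forces $e(Y\oplus\Sigma X)\potimes{n}\otimes T=0$.

(c) We may assume that $X$ has finitely many cells, $r$ even and $s$ odd. By the same filtration, it suffices to kill $(\Fp^{r|s})\potimes{n}$. For large~$m$, the $p$-core $(m(p-1),\dots,2(p-1),p-1)$ contains a rectangle with $r+1$ rows and $s+1$ columns. Its central idempotent is $p$-integral, and it kills $(\mathbb{Q}^{r|s})\potimes{n}$ by the hook theorem~\cite{BR}. Reduce modulo~$p$.
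\end{proof}

\begin{Prop}[Amalgamation]
\label{prop:amalg}
Let $F_i:\cK\to\cL_i$ be tt-functors, $i=1,2$, and let $w_i\in\Spc(\cL_i)$ lie over the same point~$z$. If $\cK$ satisfies the splitting principle, then $\cL_1\otimes_\cK\cL_2$ has a point over both $w_1$ and~$w_2$.
\end{Prop}

\begin{proof}
Localize at $z$, $w_1$ and~$w_2$. By Lemma~\ref{lem:compact} it suffices to show $N_1\boxtimes N_2\neq0$ for non-zero $N_i\in\cL_i$. Consider the rings $R_i=F_{i*}(N_i^\vee\otimes N_i)$ in $\Ind(\cK)$, with units~$\eta_i$. They satisfy $R_i\otimes N\neq0$ for $N\neq0$, and $\End(N_1\boxtimes N_2)=\Hom(\unit,R_1\otimes R_2)$.

Suppose that $\eta_1\otimes\eta_2=0$. Then $\eta_1$ factors through some $g:\unit\to Z$ in~$\cK$ with $g\otimes\eta_2=0$. Let $f:X\to\unit$ be the fiber of~$g$. As the $R_i$ are rings, $f\otimes R_1=0$ and $g\otimes R_2=0$. Lemma~\ref{lem:rank} now gives the contradiction
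\[
\rk Z=\rk(\unit\oplus\Sigma X)>\rk(\Sigma X)=\rk(Z\oplus\Sigma\unit)>\rk Z.\qedhere
\]
\end{proof}

It follows that the splitting principle is stable under tensor products over the base, including field extensions: amalgamate twice to lift a point to $\Perf(A\otimes B)$. \emph{From now on, all tt-categories satisfy the splitting principle.}

\section{Eigenvalues and free algebras}
\label{se:eigen}

In Sections~\ref{se:eigen} to~\ref{se:line}, the field $k$ is algebraically closed and $\kappa=\kappa_k$. Categories and algebras are $\kappa$-linear, and their unadorned tensor products are over~$\kappa$. We write $\cK_\ell=\cK\otimes_k\ell$ for a field extension~$\ell/k$.

\begin{Def}
Let $v$ be a self-map of $X\in\cK_z$, of degree zero. A scalar $c$ is an \emph{eigenvalue} of~$v$ at~$z$ if $v-c$ is not invertible at~$z$. We call $v$ \emph{algebraic at~$z$} if it satisfies a non-zero polynomial in~$\cG_z$. In that case $X=\bigoplus_cX_c$ in~$\cG_z$, with $v-c$ nilpotent on~$X_c$, and $X_c\neq0$ exactly for the eigenvalues. The point $z$ is \emph{algebraic} if all self-maps in~$\cK_z$ are algebraic at~$z$.
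\end{Def}

\begin{Lem}
\label{lem:eigen}
\begin{enumerate}[\rm(a)]
\item A self-map $v$ of $X$ has at most $\rk_z(X\oplus\Sigma X)$ eigenvalues at~$z$.
\item If $v$ is not algebraic at~$z$, then $t$ is an eigenvalue of~$v$ at some point of $\cK_{k(t)}$ over~$z$.
\item Let $\cK\to\cL$ be a tt-functor with $w\mapsto z$. Then $v$ is algebraic (resp.\ nilpotent) at~$z$ if and only if it is so at~$w$. In particular, images of algebraic points are algebraic.
\item Every point of $\cK$ is the image of an algebraic point of~$\cK_\ell$, for some algebraically closed~$\ell$.
\end{enumerate}
\end{Lem}

\begin{proof}
(a) For distinct eigenvalues $c_1,\dots,c_r$, the cone of $\prod(v-c_i)$ is the sum of the $r$ non-zero objects $\cone(v-c_i)$. Apply Lemma~\ref{lem:rank}.

(b) The object of $\Ind(\cK_z)$ underlying $\cone(v-t)$ is the colimit of $X$ along all non-zero polynomials in~$v$. By assumption no non-zero $N\in\cK_z$ kills it. Apply Lemma~\ref{lem:compact}.

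(c) Suppose that $v$ is algebraic at~$w$ but not at~$z$. By (b) and amalgamation, $t$ is an eigenvalue at a point of $\cL_{k(t)}$ over~$w$. This is absurd, since $v$ satisfies a polynomial over~$k$ there. The claim on nilpotence follows, because the eigenvalues at $z$ and~$w$ agree.

(d) By (a) and~(b), finitely many field extensions make a given self-map algebraic. Treat all self-maps in~$\cK_z$ by transfinite induction, and repeat this countably many times. Every self-map in the colimit is defined at some stage.
\end{proof}

\begin{Rem}
\label{rem:values}
Let $C$ be an algebra and $c\in\Spc(C)$. We say that $x\in\pi_0C$ \emph{vanishes} at~$c$ if it is not invertible at~$c$. Then $x^2$ is zero at~$c$, since $x^2\otimes\cone(x)=0$. The elements vanishing at~$c$ form a prime ideal, which depends on $c$ in a patch-continuous way~\cite{Balmer10}.

A tuple $x\in(\pi_0C)^m$ thus gives a prime $\mathfrak{p}(c)$ of $k[x_1,\dots,x_m]$. Let $h\in\Omega^m$ be any tuple in an extension field $\Omega/k$ whose ideal of relations over~$k$ is~$\mathfrak{p}(c)$. Then $x$ \emph{takes the value}~$h$ at some point of $C\otimes_k\Omega$ over~$c$, meaning that all $x_i-h_i$ vanish there. Indeed, $x$ takes some value $h'\in\ell^m$ at an algebraic point over~$c$. Lift that point to a common extension of $\ell$ and~$\Omega$ in which $h=h'$.
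\end{Rem}

The next lemma is the argument of~\cite[\S3]{HS}.

\begin{Lem}
\label{lem:HS}
Let $t$ be a self-map of~$N$ such that $t\otimes1-1\otimes t$ is nilpotent. Every $X\in\ideal{N}$ has a self-map~$v$ which commutes with all graded endomorphisms of~$X$ and satisfies $v\otimes1=1\otimes t^q$ on $X\otimes N$, for some power $q$ of~$p$.
\end{Lem}

\begin{proof}
Call $v$ \emph{compatible} if $v\otimes1=1\otimes t^q$. Taking $p$-th powers, we may increase $q$ at will, and it is enough that the difference be nilpotent. By duality we also have $v^\vee\otimes1=1\otimes t^q$.

Let $v,v'$ be compatible self-maps of $X,X'\in\ideal{N}$, for the same~$q$. The self-map $D=v^\vee\otimes1-1\otimes v'$ of $X^\vee\otimes X'$ satisfies $D\otimes N=0$. The objects $Z$ with $D\otimes Z$ nilpotent form a thick $\otimes$-ideal, so $D$ is nilpotent. After taking $p$-th powers, $v$ and~$v'$ therefore commute with all graded morphisms $X\to X'$. It follows that the objects of $\ideal{N}$ with a compatible self-map are closed under cones and retracts. They include all $N\otimes Y$.
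\end{proof}

\begin{Not}
\label{not:free}
Let $O=\Sym(\Sigma^n\kappa)$ be the free algebra on a class $\iota$ of degree~$n$. By~\cite[IX.2.1]{BMMS}, $\pi_*O$ is free graded-commutative over $\pi_*\kappa$ (polynomial if $p=2$) on the classes $Q^I\iota$, for admissible Dyer--Lashof sequences $I$ of suitable excess.

Let $x_1,x_2,\ldots\in\pi_0O$ be the even generators if $p$ is odd, and the squares of the generators if $p=2$, moved to degree zero by powers of~$u$. A class $w\in\pi_nC$ defines a map $O\to C$ and elements $x_i(w)\in\pi_0C$. These are additive in~$w$. The algebra $C\otimes_O\kappa$ is obtained from $C$ by \emph{killing}~$w$.
\end{Not}

\begin{Prop}
\label{prop:free}
If all $x_i(w)$ vanish at $c\in\Spc(C)$, then $c$ lifts to $C\otimes_O\kappa$.
\end{Prop}

\begin{proof}
\emph{Step 1. As an augmented $E_1$-algebra, $O\simeq\bigotimes_iO_i$, where $x_i\in\pi_0O_i$ and the $O_i$-module $\cone(x_i)$ is finitely built from~$\kappa$.}

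For $p=2$, take the free $E_1$-algebras on the generators. Let $p$ be odd. If $\lambda$ is a generator of degree $2m-1$, then $\beta Q^m\lambda$ is again a generator. Indeed, if $\lambda=\beta^\epsilon Q^sy$ with $2s>|y|$, then $m\leq ps-\epsilon$, which is the admissibility condition.

Let $T=\Fp\langle t_1,\dots,t_{p-1}\rangle$ be the cobar construction on the coalgebra dual to $\Fp[t]/t^p$, with $t_j$ of weight $j$ and degree $2mj-1$. Its homology is exterior on~$t_1$ and polynomial on a class $\xi$ of weight~$p$. The free $E_\infty$-algebra over $\Fp$ on $\lambda$ vanishes in weights $2,\dots,p-1$. So it receives a weight-preserving $E_1$-map from~$T$ with $t_1\mapsto\lambda$. For degree reasons, $\xi$ goes to a multiple of $\beta Q^m\lambda$.

This multiple is not zero (compare~\cite{Kochman}). Otherwise the map would extend to the cobar construction for $\Fp[t]/t^{p+1}$. Applying the bar construction, we would get a non-primitive class of weight~$p$ and degree $2mp$ in the free algebra on a class $y$ of degree~$2m$. But that part is spanned by the primitive class~$y^p$.

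Now take $O_i=\kappa\otimes T$ for each pair $(\lambda,\beta Q^m\lambda)$, and a free $E_1$-algebra for each remaining even generator. Since $O$ is commutative, these maps multiply to an $E_1$-map $\bigotimes O_i\to O$, which is bijective on homotopy. Each $\cone(x_i)$ is concentrated in finitely many weights and has finite rank, so it is built from~$\kappa$.

\smallbreak
\emph{Step 2. Let $L$ be an algebra and $X\in\Perf(L\otimes O)$ with $X\otimes_O\kappa=0$. Then $X\otimes\cone(x_1)\otimes\cdots\otimes\cone(x_N)=0$ for some~$N$.}

For some $N$, the module $X$ is induced from a perfect module $X'$ over $L\otimes O_{\leq N}$, and $\Hom(X',L)=\Hom(X,L)=0$. Restricted to $L\otimes O_{\leq N}$, the Koszul object $K=\cone(x_1)\otimes\cdots\otimes\cone(x_N)$ is a sum of shifts of a module finitely built from~$L$. Hence $X^\vee\otimes K=\Hom(X',K)=0$.

\smallbreak
\emph{Step 3.} Let $L=C_c$. For $X\in\Perf(O)$ and a class $w'$ of degree~$n$, write $X(w')$ for the corresponding base change. Suppose that $X(w_0)=0$ over~$L$ and that all $x_i(w_1-w_0)$ vanish at~$c$. Apply Step~2 to $X(w_0+\iota)$ and substitute $\iota=w_1-w_0$. As $L$ is local, we get $X(w_1)=0$.

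Taking $(w_0,w_1)=(0,w)$ and $(w,0)$, we see that $c$ and the point of~$\kappa$ have the same image in $\Spc(O)$. We conclude by amalgamation.
\end{proof}

\section{The Nullstellensatz}
\label{se:null}

We write $\delta:\Spc(\cK)\to\Spc(\cK\otimes\cK)$ for the map induced by multiplication. A point $z$ is rational if $\delta(z)$ is the only point over $(z,z)$.

\begin{Thm}
\label{thm:alg}
Every algebraic point of a $\kappa$-algebra is rational.
\end{Thm}

Any algebra is obtained from $\kappa$ by killing classes transfinitely often; killing the zero class adjoins a free generator. We argue by induction along such a presentation. Images of algebraic points are algebraic, and at limit ordinals the fiber over $(z,z)$ is a limit of singletons. So only the successor step needs proof.

\begin{Not}
Let $B$ be obtained from $A$ by killing $a\in\pi_{n-1}A$. Let $z$ be an algebraic point of~$B$ whose image $y\in\Spc(A)$ is rational. Put
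\[
E=B\otimes B,\qquad B'=B\otimes_AB,\qquad\Lambda=A\otimes_{A\otimes A}A,
\]
and let $Z\subseteq\Spc(E)$ be the fiber over $(z,z)$. All points of~$Z$ map to~$\delta(y)$, so they lift to~$B'$ by amalgamation. We suppose that $Z$ contains a point $\omega\neq\delta(z)$, and we seek a contradiction.

A map $B'\to C$ consists of two maps $B\to C$ and a path $\gamma$ between their restrictions to~$A$. Comparing the two null-homotopies of~$a$ along~$\gamma$ gives a class $w\in\pi_nB'$. Killing $w$ yields the multiplication $B'\to B$.

A map $\Lambda\to C$ consists of a map $A\to C$ and a loop at it. Evaluating the loop on~$a$ gives a class $\sigma\in\pi_n\Lambda$. This class is additive under composition of loops and invariant under conjugation by paths. Composing $\gamma$ with a loop adds $\sigma$ to~$w$.
\end{Not}

We first find a function on~$Z$ that distinguishes $\omega$ from $\delta(z)$.

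\begin{Lem}
\label{lem:function}
There are $\phi\in\pi_0B'$ and $\psi\in\pi_0\Lambda$ such that:
\begin{enumerate}[\rm(i)]
\item $\phi\otimes1-1\otimes\phi=\psi$ in the ring $B'\otimes_EB'=E\otimes_{A\otimes A}\Lambda$;
\item $\psi$ vanishes at all points of $\Lambda$ over~$y$;
\item $\phi$ vanishes at some point over $\delta(z)$, and fails to vanish at some point over~$\omega$.
\end{enumerate}
\end{Lem}

\begin{proof}
The point $\omega$ does not lift to~$B$. By Proposition~\ref{prop:free} and patch-compactness, there is an $m$ such that $x_1(w),\dots,x_m(w)$ vanish simultaneously at no lift of $\omega$ to~$B'$. Write $x=(x_1,\dots,x_m)$. Let $\Omega/k$ be algebraically closed of infinite transcendence degree. Let $H\subseteq\Omega^m$ be the set of values of $x(\sigma)$ at points of $\Lambda\otimes_k\Omega$ over~$y$.

Take two such points and amalgamate them over~$\kappa_\Omega$. The resulting point maps to a point of $A\otimes A$ over $(y,y)$, which must be~$\delta(y)$. Amalgamating once more, with~$A$ over $A\otimes A$, we obtain an algebra and a point of it for which the base points of the two loops are joined by a path. We can then compose one loop with the inverse of the other. Hence $H$ is a subgroup of~$\Omega^m$.

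By Remark~\ref{rem:values}, $H$ is the set of tuples whose prime lies in a certain patch-closed subset of $\Spec k[x]$. So the Zariski closure $\bar H$ is a subgroup defined over~$k$, and $H$ contains the points that are generic over~$k$ in a component of~$\bar H$. Any $h\in\bar H$ is the difference of two such points, namely $h+g$ and~$g$ with $g$ generic over $k(h)$ in the identity component. Thus $H=\bar H$.

Let $h$ be a value of $x(w)$ at a point of $B'\otimes_k\Omega$ over~$\omega$. If $h\in H$, we amalgamate as above with a loop of value $-h$ and compose $\gamma$ with that loop. This gives a lift of $\omega$ at which $x(w)$ vanishes, contrary to the choice of~$m$. So $h\notin H$.

A closed subgroup of a vector group is cut out by additive polynomials. Choose an additive $\Phi\in k[x]$ with $\Phi(H)=0$ and $\Phi(h)\neq0$. Put $\phi=\Phi(x(w))$ and $\psi=\Phi(x(\sigma))$, where the loop in $B'\otimes_EB'$ is the difference of the two paths. Then (i) holds by additivity and (ii) by the definition of~$H$. Finally $\phi$ maps to zero in~$B$, which gives~(iii).
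\end{proof}

We now replace $A$ by~$A_y$ and $B$ by~$B_z$, and form $E$, $B'$ and~$\Lambda$ accordingly. Properties (i)--(iii) persist, and $Z$ is the intersection of the sets $\supp(M\boxtimes M)$ for non-zero $M\in\Perf(B)$. The next step realizes the function $\phi$ by a self-map.

\begin{Lem}
\label{lem:selfmap}
There are a non-zero $M\in\Perf(B)$, a power $q$ of~$p$ and a central $v\in\End^*(M\boxtimes M)$ of degree zero such that $v-\phi^q$ is nilpotent at every point of $B'$ over~$Z$.
\end{Lem}

\begin{proof}
By (ii) and Lemma~\ref{lem:compact}, we have $\psi^q\otimes N_0=0$ for some non-zero $N_0\in\Perf(A)$ and some power $q$ of~$p$. Write $A$ as a filtered colimit of perfect $A\otimes A$-modules $Y$ equipped with maps $g:A\otimes A\to Y$ lifting the multiplication. We use the same letters for their base changes to $E$ and~$B'$.

For $Y$ far enough in the system, $\phi^{pq}\in\pi_0B'$ lifts to an $E$-linear map $s:\unit\to Y$. Over~$B'$, the map $s-\phi^{pq}g$ becomes $\psi^{pq}$ in the colimit, by~(i). Since $N_0$ is compact, we may enlarge $Y$ so that $(s-\phi^{pq}g)\otimes N_0=0$ over~$B'$. Thus
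\begin{equation}
\label{eq:s}
s=\phi^{pq}g\qquad\text{at every point of $B'$ over $Z$.}
\end{equation}
Note that $g$ is a split monomorphism over~$B'$. Note also that $r=\rk(Y\oplus\Sigma\unit)$ is constant on~$Z$, because $Y$ comes from $A\otimes A$ and $Z$ maps to the single point~$\delta(y)$.

In $\Perf(E)\otimes_k\Perf(\bbP^1)$, with coordinates $t_0,t_1$, consider the pencil
\[
f=t_0^p\,s-t_1^p\,g:\ \cO(-p)\longrightarrow Y.
\]
Take a point over~$Z$ and lift it to~$B'$. By~\eqref{eq:s}, we have $f=h^pg$ there, with $h=t_0\phi^q-t_1$. If $h$ vanishes at the point, then $f$ is zero there and $\rk(\cone f)=r$ by Lemma~\ref{lem:rank}(b). Otherwise $f$ is a split monomorphism in germs, so the connecting map of its triangle is zero at the point. In that case
\[
\rk(\cone f)<\rk(\cone f\oplus\unit)=\rk Y<r.
\]
By~\eqref{eq:locus}, there is a compact object $W$ whose support over~$Z$, pulled back to~$B'$, is exactly the graph $t_1=\phi^qt_0$.

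This graph avoids $t_0=0$. By Lemma~\ref{lem:compact}, after tensoring $W$ with some $M\boxtimes M$ we may assume that its restriction to $t_0=0$ is zero. Then $t=t_1/t_0$ acts on~$W$, and so on its push-forward $N\in\Perf(E)$.

Let $\zeta'$ be a point of $B'$ over~$Z$. The graph has a point over~$\zeta'$, and push-forward from $\bbA^1$ is conservative, so $N$ does not vanish at~$\zeta'$. Moreover $t-\phi^q$ is nilpotent on $W$ at all points over~$\zeta'$. By Lemma~\ref{lem:compact}, it is nilpotent on~$N$ at~$\zeta'$. Hence $t\otimes1-1\otimes t$ is nilpotent at~$\zeta'$, and therefore at every point of~$Z$ by Lemma~\ref{lem:eigen}(c).

By Lemma~\ref{lem:compact} and patch-compactness, we can choose $M\neq0$ with $\supp(M\boxtimes M)\subseteq\supp(N)$ such that $t\otimes1-1\otimes t$ is nilpotent after tensoring with $M\boxtimes M$. Apply Lemma~\ref{lem:HS} to $N\otimes(M\boxtimes M)$ and $X=M\boxtimes M$. The resulting $v$ agrees with a power $t^{q'}$ after tensoring with an object that is non-zero at every~$\zeta'$. So $v-\phi^{qq'}$ is nilpotent at every~$\zeta'$.
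\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
By the K\"unneth formula, $v=\sum m_i\otimes m_i'$ for finitely many homogeneous $m_i,m_i'\in\End^*(M)$. Let $D$ be the graded $\pi_*\kappa$-algebra they generate in the endomorphisms of~$M$ in~$\cG_z$.

We claim that $D$ has finite rank. Put $X=M\oplus\Sigma M$. By Lemma~\ref{lem:rank}(c), some non-zero $\sum a_\tau\tau\in\Fp S_j$ kills $(X^\vee\otimes X)\potimes{j}$. Composing with multiplication gives a non-trivial multilinear identity in $\End^0(X)$. As $z$ is algebraic, the endomorphisms of $X$ in~$\cG_z$ form an algebraic algebra with a polynomial identity. Such an algebra is locally finite~\cite{Kaplansky}. The claim follows, since $D_0\oplus D_1$ embeds in a finitely generated subalgebra of it.

Let $e\in D_0$ be a primitive idempotent. Modulo a nilpotent ideal, $eDe$ is either $\pi_*\kappa$, or $\pi_*\kappa[\theta]$ with $\theta$ of degree one and $\theta^2=u$. In both cases, a central element of degree zero in $eDe\otimes eDe$ is a scalar plus a nilpotent. Indeed, in the second case $\theta\otimes\theta$ anticommutes with $\theta\otimes1$ for $p$ odd, and $u^{-1}\theta\otimes\theta-1$ is nilpotent for $p=2$. So $(v-c)(e\otimes e)$ is nilpotent in $D\otimes D$ for some $c\in k$.

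Let $\zeta'$ be any point of $B'$ over~$Z$. The algebra $D\otimes D$ acts on $M\boxtimes M$ in $\cG_{\zeta'}$, and $e\otimes e$ cuts out a non-zero summand. Both $v-c$ and $v-\phi^q$ are nilpotent on that summand. Hence $\phi^q-c$ vanishes at~$\zeta'$. As $c$ does not depend on~$\zeta'$, this contradicts Lemma~\ref{lem:function}(iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:null}]
Here $k$ is again arbitrary. Lift the given point to an algebra~$A$, and then to an algebraic point $w$ of some $A\otimes_k\kappa_\ell$, by Lemma~\ref{lem:eigen}(d). By Theorem~\ref{thm:alg}, $w$ is rational. Let $x$ be its image in $\Spc(\cK\otimes_k\kappa_\ell)$. Any point over $(x,x)$ lifts to a point over $(w,w)$, by two amalgamations. So it equals~$\delta(x)$.
\end{proof}

\section{Families over the projective line}
\label{se:line}

We need a way to descend from a family of objects to a single compact object. The key statement is a Jacobson property of the fibers. Let $\pi$ denote the projection from $\cK\otimes_k\Perf((\bbP^1)^N)$ to~$\cK$, on spectra as well as on objects. Put $G=(\cO\oplus\cO(1))^{\boxtimes N}$. As $G$ is a generator, Lemma~\ref{lem:compact} gives
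\begin{equation}
\label{eq:proj}
\pi(\supp W)=\supp\pi_*(W\otimes G).
\end{equation}

\begin{Prop}
\label{prop:line}
Let $C$ be a constructible subset of $\Spc(\cK\otimes_k\Perf((\bbP^1)^N))$ and $z\in\pi(C)$. There are a compact object $W$ and a quasi-compact open $U\ni z$ such that $z\in\pi(\supp W)$ and $\supp(W)\cap\pi^{-1}(U)\subseteq C$.
\end{Prop}

\begin{proof}
The general case follows from the case $N=1$ by induction. Indeed, projecting along one factor gives $W'$ and~$U'$. The set $C'=U'\cap\pi'(\supp W')$ is constructible by~\eqref{eq:proj}. The induction hypothesis for~$C'$ gives $W''$ and~$U$, and we take $W=W'\otimes W''$.

So let $N=1$ and $C=\supp(W_1)\smallsetminus\supp(W_2)$. We may replace $\cK$ by~$\cK_z$. It then suffices to find a non-zero $W\in\ideal{W_1}$ with $W\otimes W_2=0$ and $z\in\pi(\supp W)$. For then $W\oplus\Sigma W$ and these relations extend over some~$U$.

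Lift a point of $C$ over~$z$ to an algebraic point over a field~$\ell$. The coordinate takes a value $\lambda\in\bbP^1(\ell)$ there. So the lifted point is the image, under the section~$\lambda$, of an algebraic point $z'$ of~$\cK_\ell$ (see~\cite[Thm.\,1.7]{Balmer18}). Writing $W(\mu)$ for the fiber at~$\mu$, we have $W_1(\lambda)\neq0$ and $W_2(\lambda)=0$ at~$z'$.

Over $(\cK_\ell)_{z'}$, the object $W_2$ is supported on the affine line $\bbP^1\smallsetminus\{\lambda\}$. Its push-forward has a self-map whose eigenvalues are the $\mu$ with $W_2(\mu)\neq0$. By Lemma~\ref{lem:eigen}(a), there is thus a $c\in\bbP^1(k)$ with $W_2(c)=0$. If $W_1(c)\neq0$, take $W=W_1\otimes\cO_c$.

Otherwise, choose a coordinate $t$ with $c=\infty$. Then $X_i=\pi_*W_i$ has a self-map~$t_i$ induced by~$t$. At~$z'$, the scalar $\lambda$ is an eigenvalue of~$t_1$ and not of~$t_2$. Let $X^\flat\in\cG_{z'}$ be the sum of the summands $(X_1)_\mu$ over the eigenvalues $\mu$ of~$t_2$. Put $n=\rk(X^\flat)+1$, and choose a non-zero idempotent $e\in\Fp S_n$ that kills $(X^\flat)\potimes{n}$. For $b\in k$, consider the self-map
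\[
\Psi=(b-t_1)\potimes{n}\otimes1\;-\;(b-t)\cdot1\otimes(b-t_2)\potimes{(n-1)}
\]
of $eX_1\potimes{n}\otimes X_2\potimes{(n-1)}$ over~$\bbA^1$. Put $W=W_1\otimes\cone(\Psi)$. At~$z'$, the eigenvalues of $\Psi(\mu)$ are
\[
\prod_{i=1}^n(b-\alpha_i)-(b-\mu)\prod_{j=1}^{n-1}(b-\beta_j),
\]
where $\alpha$ is a multiset of eigenvalues of~$t_1$ that occurs in $eX_1\potimes{n}$, and the $\beta_j$ are arbitrary eigenvalues of~$t_2$.

By the choice of~$e$, each such $\alpha$ contains a scalar that is not an eigenvalue of~$t_2$. So if $\mu$ is an eigenvalue of~$t_2$, the above polynomial in~$b$ is non-zero. Choose $b$ outside the roots of these finitely many polynomials. Then the self-map $t$ of $\pi_*(W\otimes W_2)$ has no eigenvalue at the algebraic point~$z'$. So this object vanishes at~$z'$, hence at~$z$, and $W\otimes W_2=0$.

On the other hand, Lemma~\ref{lem:rank}(a) with $Y=(X_1)_\lambda$ shows that a multiset of the form $\alpha=\beta\cup\{\lambda\}$ does occur. So $\Psi(\lambda)$ has the eigenvalue zero, and $W(\lambda)\neq0$ at~$z'$.
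\end{proof}

\begin{Cor}
\label{cor:descent}
Let $S$ be a finitely generated commutative $k$-algebra in the ordinary sense, and let $R\in\Ind(\cK)$ be the object underlying some $\cM\in\cK\otimes_k\Perf(S)$. Suppose that $R\otimes N\neq0$ in $\Ind(\cK_z)$ for all $N\notin z$. Then there are $P\in\cK$ and a quasi-compact open $U$ such that $z\in\supp(P)\cap U$ and $P\in\Loc(R)$ over~$U$.
\end{Cor}

\begin{proof}
Pushing forward along a closed immersion, we may assume $\Spec S=\bbA^N\subset(\bbP^1)^N$. By Lemma~\ref{lem:compact}, $C=\supp(\cM)$ has a point over~$z$. Take $W$ and $U$ from Proposition~\ref{prop:line}, and put $P=\pi_*(W\otimes G)$. Over~$U$, the object $W\otimes G$ is supported on~$\bbA^N$ and belongs to~$\ideal{\cM}$. It is thus finitely built from objects $\cM\otimes X$ with $X\in\cK$, and $P$ is built from the $R\otimes X$.
\end{proof}

\section{Reduction to the diagonal}
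\label{se:diag}

Until the proof of Theorem~\ref{thm:main}, let $\cK$ be smooth over $\kappa=\kappa_k$, with $k$ algebraically closed. Smoothness is preserved by base change and by localization. For $X\in\cK$, we have $\Delta\otimes(X\boxtimes\unit)\simeq\Delta\otimes(\unit\boxtimes X)$. So both projections agree on $\supp(\Delta)$. The image of $\delta$ lies in $\supp(\Delta)$, since the unit is a retract of the restriction of~$\Delta$ to the diagonal.

\begin{Lem}
\label{lem:sky}
Let $S$ be an ordinary commutative $k$-algebra, and let $M\in\cK\otimes_k\Perf(S)$ satisfy $M\boxtimes_SM\in\ideal{\Delta}$. For every $T\in\Ind(\cK\otimes_k\Perf(S))$, the object
\[
\Hom(M,T)\otimes_{S\otimes_k\kappa}M
\]
is finitely built from objects $T\otimes X$ with $X$ compact. If $M$ is a skyscraper, then:
\begin{enumerate}[\rm(a)]
\item its support is a single point;
\item $\Hom^*(X,M)$ has finite rank for every compact~$X$;
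\item $T\otimes M\neq0$ implies $M\in\Loc(T)$.
\end{enumerate}
\end{Lem}

\begin{proof}
For a kernel $Y$, put $\Phi_Y(T)=\mathrm{pr}_{2*}(Y\otimes(T\boxtimes\unit))$. If $Y=\Delta\otimes(X\boxtimes X')$, this is $T\otimes X\otimes X'$. If $Y=M^\vee\boxtimes M$, it is $\Hom(M,T)\otimes M$. This proves the first claim, which applies to $M^\vee$ as well.

Let $M$ be a skyscraper. Given $x,x'\in\supp(M)$, amalgamation gives a point over $(x,x')$. It lies in $\supp(M\boxtimes M)\subseteq\supp(\Delta)$, so $x=x'$. For~(b), the object $\Hom(M^\vee,X^\vee)\otimes M^\vee$ is compact, and it is a sum of shifts of~$M^\vee$. For~(c), we have $\Hom(M^\vee,T\otimes X)\neq0$ for some compact~$X$. So a non-empty sum of shifts of $M^\vee$ lies in $\Loc(T)$.
\end{proof}

\begin{Prop}
\label{prop:exist}
Every rational point $x$ of $\cK$ is the support of a skyscraper.
\end{Prop}

\begin{proof}
The fiber over $(x,x)$ is $\{\delta(x)\}\subseteq\supp(\Delta)$. By patch-compactness, there are $M\notin x$ and a quasi-compact open $U\ni x$ such that the part of $\supp(M\boxtimes M)$ over $U\times U$ lies in $\supp(\Delta)$. So $M$ is a skyscraper in $\cK(U)$, supported at~$x$.

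Let $T\in\Ind(\cK)$ be its image under the right adjoint of the localization. By Lemma~\ref{lem:sky}(b), $\Hom^*(X,T)$ has finite rank for all $X\in\cK$. As $\Delta$ is finitely built from external products, $T=\Phi_\Delta(T)$ is compact. It is killed by all objects supported outside~$U$, so $\supp(T)=\{x\}$. Hence $\supp(T\boxtimes T)=\{\delta(x)\}$.
\end{proof}

\begin{Prop}
\label{prop:family}
Let $z\in\Spc(\cK)$. There are a finitely generated domain $S$ over~$k$, an object $\cM\in\cK\otimes_k\Perf(S)$ whose non-zero fibers $\cM_s$ are skyscrapers, an object $P\in\cK$ and a quasi-compact open~$U$, such that
\begin{enumerate}[\rm(a)]
\item $z\in\supp(P)\cap U\subseteq\overline{\{z\}}$;
\item over~$U$, the object $P$ lies in the localizing $\otimes$-ideal generated by the objects underlying the~$\cM_s$, for $s\in\Spec S$.
\end{enumerate}
\end{Prop}

\begin{proof}
Lift $z$ to a rational point of some~$\cK_\ell$, as in the proof of Theorem~\ref{thm:null}. Proposition~\ref{prop:exist} gives a skyscraper $M\in\cK_\ell$ over~$z$. Both $M$ and the relation $M\boxtimes M\in\ideal{\Delta}$ are defined over a finitely generated subalgebra $S\subseteq\ell$. This gives~$\cM$, whose generic fiber $\cM_\eta$ lies over~$z$.

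Choose $Y\in\cK$ such that $V=\Hom(Y,\cM)$ is non-zero at~$\eta$. By Lemma~\ref{lem:sky}(b), there is a map $V_0\to V$ from a non-zero finite free $S\otimes_k\kappa$-module which is an equivalence at~$\eta$. Let $Q$ be its cone. By Lemma~\ref{lem:sky}, $V\otimes\cM^\vee$ is compact. So $Q\otimes\cM^\vee$ is compact and vanishes at~$\eta$. After inverting an element of~$S$, it is zero. Then
\begin{equation}
\label{eq:V}
V_0\otimes_Sk(s)\xrightarrow{\ \sim\ }V\otimes_Sk(s)\qquad\text{whenever }\cM_s\neq0.
\end{equation}
Now take $P$ and $U$ from Corollary~\ref{cor:descent}. Since the residue fields generate the derived category of~$S$ \cite{Neeman}, part~(b) holds.

For~(a), let $X\in\cK$ with $z\in\supp(X)$, and let $L$ be the finite localization of $\Ind(\cK)$ that kills~$X$. We claim that $L\cM_s=0$ for all~$s$. This is clear for $s=\eta$, so $V'=\Hom(Y,L\cM)$ has $S$-torsion homotopy.

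Suppose that $L\cM_s\neq0$. As $\cM_s$ is supported at one point, $X\otimes\cM_s=0$, and so $L\cM_s=\cM_s$. By~\eqref{eq:V}, the map $V_0\to V'$ becomes an equivalence after tensoring with~$k(s)$, and hence with every $S_s/\mathfrak{m}_s^n$. By Krull's intersection theorem, $\pi_*V_0\to\pi_*V'$ is injective. This is impossible for a map from a non-zero free module to a torsion module. The claim follows.

By~(b), $LP=0$ over~$U$. That is, $\supp(P)\cap U\subseteq\supp(X)$. Intersecting over all such~$X$ gives~(a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Now $k$ and $\cK$ are as in the theorem. The above results apply to $\cL=\cK\otimes_k\kappa_{\bar k}$.

By Proposition~\ref{prop:family}(a), a closed subset of $\Spc(\cL)$ contains a constructible neighborhood of each of its points. It is therefore patch-open, hence constructible. So all open subsets are quasi-compact, and $\Spc(\cL)$ is noetherian. The map $\Spc(\cL)\to\Spc(\cK)$ is continuous and surjective, which proves~(a).

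For a point $z$ of a noetherian spectrum, write $\Gamma_z$ for the Balmer--Favi idempotent. Recall from~\cite[\S3 and Thm.\,4.1]{BHS} that the $\Gamma_z$ generate the big category as a localizing $\otimes$-ideal. Recall also that stratification is equivalent to the minimality of each $\Loc(\Gamma_z)$. For a skyscraper $M$, write $\underline{M}$ for its underlying object. Then $\Gamma_z\otimes\underline{M}$ equals $\underline{M}$ if $M$ lies over~$z$, and is zero otherwise.

By patch-compactness, finitely many of the sets $\supp(P)\cap U$ of Proposition~\ref{prop:family} cover $\Spc(\cL)$. For $x\in\supp(P)\cap U$, we have $\Gamma_x\in\Loc(\Gamma_x\otimes P)$. So $\Gamma_x$ lies in the localizing $\otimes$-ideal generated by those $\underline{\cM_s}$ that lie over~$x$. In particular some $\cM_s$ lies over~$x$. This proves (d) and the existence part of~(c).

It also shows that the objects underlying skyscrapers generate $\Ind(\cL)$ as a localizing $\otimes$-ideal. The unit of $\cK$ is a retract of the object underlying the unit of~$\cL$, and $\cK$ generates~$\cL$. So the same holds in $\Ind(\cK)$. Therefore, for $z\in\Spc(\cK)$,
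\begin{equation}
\label{eq:gen}
\Loc(\Gamma_z)=\Loc\big(\,\underline{M}\ \big|\ M\text{ a skyscraper over }z\,\big).
\end{equation}

Let $T\in\Loc(\Gamma_z)$ be non-zero. By~\eqref{eq:gen}, $T\otimes M\neq0$ for some skyscraper $M$ over~$z$. Lemma~\ref{lem:sky}(c), whose proof is valid over any field, and the projection formula give $\underline{M}\in\Loc(T)$.

Let $M'$ be any other skyscraper over~$z$. By amalgamation over~$\cK$, the external product of $M$ and~$M'$ over~$\cK$ is non-zero. Forgetting scalars is conservative, so $\underline{M}\otimes M'\neq0$. By Lemma~\ref{lem:sky}(c) again, $\underline{M'}\in\Loc(\underline{M})\subseteq\Loc(T)$. Now \eqref{eq:gen} gives $\Loc(T)=\Loc(\Gamma_z)$, which proves~(b).

In particular $\Loc(\underline{M})=\Loc(\Gamma_z)$ for every skyscraper $M$ over~$z$. This gives the rest of~(c).
\end{proof}

\section{Applications}

Corollary~\ref{cor:rings} is the case $\cK=\Perf(A)$ of Theorem~\ref{thm:main}. By~\cite[\S\S8--9]{BHS}, stratification over a noetherian spectrum also has the following consequences.

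\begin{Cor}
For $\cK$ as in Theorem~\ref{thm:main}, we have $\Supp(T\otimes T')=\Supp(T)\cap\Supp(T')$ for all $T,T'\in\Ind(\cK)$. Moreover the telescope conjecture holds: every smashing $\otimes$-ideal of $\Ind(\cK)$ is generated by compact objects.
\end{Cor}

\begin{Exa}
\label{exa:split}
Let $\mathcal{X}$ be an algebraic stack over~$k$, and let $\cK\subseteq\Perf(\mathcal{X})$ be the tt-subcategory generated by finitely many vector bundles. Let $f:\mathcal{Y}\to\mathcal{X}$ classify a complete flag in each bundle, together with trivializations of the successive quotients.

Then $f$ is a torus torsor over an iterated projective bundle, so $\cO_{\mathcal{X}}\to Rf_*\cO_{\mathcal{Y}}$ is split. Hence $f^*$ is faithful. It maps $\cK$ into the thick subcategory generated by~$\cO_{\mathcal{Y}}$, which is $\Perf(R\Gamma(\mathcal{Y},\cO))$. A faithful tt-functor is surjective on spectra~\cite[Thm.\,1.3]{Balmer18}. So $\cK$ satisfies the splitting principle.
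\end{Exa}

\begin{Exa}
Let $G$ be a finite group scheme over a perfect field~$k$, and let $\cK=\mathrm{D^b}(kG)$. The simple modules generate~$\cK$, so Example~\ref{exa:split} applies. We have $\cK\otimes_k\cK=\mathrm{D^b}(k[G\times G])$, and $\Delta$ is the finite-dimensional bimodule~$\cO(G)$. So $\cK$ is smooth.

Theorem~\ref{thm:main} thus classifies the localizing $\otimes$-ideals by the subsets of $\Spc(\cK)$, as in~\cite{BIK,BIKP}. This proof uses neither finite generation of cohomology nor elementary subgroups.
\end{Exa}

\begin{Exa}
Let $H$ be a connective cocommutative Hopf algebra in $k$-module spectra. Assume that $\pi_*H$ is finite-dimensional and that $\pi_0H$ is local with residue field~$k$. This includes unipotent finite group schemes and the chains on connected finite loop spaces.

Let $\cK$ consist of the $H$-modules with finite-dimensional homotopy. It is generated by the unit. These modules are bounded and almost perfect, so the K\"unneth formula identifies $\cK\otimes_k\cK$ with the corresponding category for $H\otimes H$. The diagonal is the dual of~$H$, so $\cK$ is smooth. Hence $\Spc(\cK)$ is noetherian and $\Ind(\cK)$ is stratified. We know of no finite generation theorem for $\mathrm{Ext}_H^*(k,k)$ in this generality, and none is needed.
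\end{Exa}

\begin{Exa}
The hypotheses of Theorem~\ref{thm:main} are stable under localization and under tensor products over~$k$. They are also stable under the separable extensions of~\cite{Balmer16}.

Indeed, let $A$ be a tt-ring in~$\cK$. It has a unique $E_\infty$-structure~\cite{Ramzi}. By separability, the diagonal of the category of $A$-modules is a retract of $(A\boxtimes A)\otimes\Delta$, so it is compact. A point of that category lifts, by amalgamation, to the modules over the image of~$A$ in some $\Perf(B)$, and these are generated by the unit. So every category obtained from smooth algebras and the above representation categories by these three operations has noetherian spectrum and is stratified.
\end{Exa}

\end{document}
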